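# Approximation Algorithms for Precedence-Constrained Scheduling on Unrelated Machines

Claude

*Autonomous unpublished manuscript*

## Abstract

We give an $O(\log^5 n/\log\log n)$-approximation algorithm for scheduling $n$ jobs with arbitrary precedence constraints on unrelated machines. The guarantee holds for makespan and for total weighted completion time, and the algorithm runs in expected polynomial time. Polylogarithmic guarantees were previously known for forest-like precedence constraints.

For unit-length jobs, the ratio improves to $O(\log^4 n)$. This refutes the conjectured polynomial hardness of Unique Machine Precedence Scheduling, unless NP has randomized polynomial-time algorithms.

We treat the machine loads as a vector cost and adapt the method that Makarychev, Ovsiankin, and Tani developed for $\ell_p$-Shortest Path.

## 1 Introduction

We study the following problem.

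**Problem 1** ($R\,|\,\mathrm{prec}\,|\,C_{\max}$). We are given a set $J$ of $n$ jobs, a partial order $\prec$ on $J$, and $m$ machines. Job $v$ takes time $p_{iv}\in\mathbb Z_{>0}\cup\{\infty\}$ on machine $i$. Each job must run without interruption on one machine, and a machine runs one job at a time. If $u\prec v$, then $u$ must finish before $v$ starts. The goal is to minimize the makespan $\max_v C_v$, where $C_v$ is the completion time of $v$.

In the variant $R\,|\,\mathrm{prec}\,|\sum w_vC_v$, jobs have weights $w_v\ge0$ and the goal is to minimize $\sum_v w_vC_v$.

Several special cases of Problem 1 are well understood. There are 2-approximations for identical machines [Gra66] and for unrelated machines without precedence constraints [LST90]. For related machines, Chudak and Shmoys [CS99] gave an $O(\log m)$-approximation, which Li [Li17] improved to $O(\log m/\log\log m)$.

On unrelated machines, Shmoys, Stein, and Wein [SSW94] obtained a polylogarithmic ratio when the precedence constraints form chains. Kumar, Marathe, Parthasarathy, and Srinivasan [KMPS09] extended this to forests and to weighted completion time. For arbitrary precedence constraints, running each job on its fastest machine gives an $m$-approximation. To our knowledge, no subpolynomial ratio was known.

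The difficulty persists when the assignment of jobs to machines is given. Davies, Kulkarni, Rothvoss, Sandeep, Tarnawski, and Zhang [DKR+22] named this case *Unique Machine Precedence Scheduling* (UMPS) and made it the starting point of their reductions to other scheduling problems. They conjectured that UMPS is hard to approximate within a polynomial factor, even for unit-length jobs.

**Our results for makespan.** We show that a polylogarithmic ratio is achievable with no restriction on the instance.

**Theorem 1.1.** There is a randomized algorithm for $R\,|\,\mathrm{prec}\,|\,C_{\max}$ that runs in expected polynomial time and always returns an $O(\log^5 n/\log\log n)$-approximation. If all finite processing times are equal, the ratio is $O(\log^4 n)$.

UMPS is the case in which each job has one finite processing time, so we get the following corollary.

**Corollary 1.2.** For every $\varepsilon>0$, approximating UMPS within $n^\varepsilon$ is not NP-hard, unless every problem in NP has a randomized polynomial-time algorithm.

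**Our results for weighted completion time.** The same rounding algorithm applies to the second objective.

**Theorem 1.3.** The guarantees of Theorem 1.1 also hold for $R\,|\,\mathrm{prec}\,|\sum w_vC_v$.

**Remark.** Problem 1 contains job shop scheduling. By a result of Mastrolilli and Svensson [MS11], it therefore has no $O(\log^{1-\varepsilon}n)$-approximation, unless NP has randomized quasi-polynomial-time algorithms. So the best possible ratio is polylogarithmic under this assumption. We do not determine its exponent.

### 1.1 Related Works

**Recursive rounding with vector costs.** Following work of Li, Xu, and Zhang [LXZ24], Makarychev, Ovsiankin, and Tani [MOT24] approximated shortest paths with vector costs. They lift the flow relaxation so that it can be conditioned, and they round it by independent choices in the blocks of a depth-$d$ recursion. They prove that the $p$-th moment of each cost coordinate grows by at most a $d$-dimensional Bell number, whose $p$-th root is $O(pd)$. Thus the losses at different levels add up and do not multiply.

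This is the idea we build on, and Lemma 4.1 is a weighted form of their bound for our sampling process. Rohwedder and Zenklusen [RZ26] recently used related rounding for Submodular Orienteering. These papers optimize over paths and trees and do not consider precedence constraints.

**Scheduling.** Random delays go back to Leighton, Maggs, and Rao [LMR94]. Our conversion of a low-congestion assignment into a schedule follows [SSW94, GPSS01]. Lift-and-project relaxations were used for precedence constraints on identical machines by Levey and Rothvoss [LR16]. Davies et al. [DKR+20] combined them with clustering to handle communication delays. The doubling argument for Theorem 1.3 is standard [HSSW97].

**Other tools.** Feige's bandwidth algorithm [Fei00] also displaces points at many scales and bounds collisions through local density. Representing a job by its first ancestor in a random order is Cohen's least-element technique [Coh97]. The telescoping of growth rates in Section 5 follows the idea of [FRT04]. We discard bad machines by filtering, as in [LV92].

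### 1.2 Technical Overview

Consider $\sqrt n$ layers of $\sqrt n$ unit jobs. Each layer has its own machine and precedes the next layer. The optimal makespan is $n$. However, the standard time-indexed LP needs only $2\sqrt n$ slots, since it can spread each job over $\sqrt n$ slots and offset consecutive layers by one slot.

One round of conditioning removes this gap. Once the start time of a job $z$ is fixed, its descendants must start later and must still respect the machine capacities. Consequently, descendants of $z$ whose expected start is within $r$ of that of $z$ bring only $O(r)$ work to any one machine.

Suppose for now that jobs have unit length and fixed machines. Suppose also that we have nested partitions of the jobs, in which every level-$k$ block consists of such descendants of one job, for $r=O(2^k)$. We delay each level-$k$ block by an independent random amount below $2^k$, and we regard the loads of the (machine, slot) pairs as a vector cost.

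A level-$k$ block has $O(2^k)$ work per machine, and the delays of its children spread this work over $2^{k-1}$ slots. So, given the delays at levels $k$ and above, the block has expected cost $O(1)$ in every coordinate. This is the situation analyzed in [MOT24]. With depth $d=O(\log n)$, every load is $O(d\log n)$ with high probability.

Two obstacles remain.

First, a general partial order comes with no recursive decomposition, and independent delays can reverse a precedence constraint. A constraint between different level-$k$ blocks needs about $2^k$ extra slack. We construct blocks for which the total slack along *every* chain is $O(\log^2 n)$ times the LP makespan.

Second, on unrelated machines a job may use machine $i$ only in the rare event that it starts long after its ancestor. We therefore measure these gaps conditioned on the machine. Each job has a machine whose normalized gaps have a small sum over all levels, and our moment inequality needs only this sum.

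### 1.3 Paper Organization

Section 2 discretizes the instance, and Section 3 presents the relaxation. Section 4 proves the moment inequality. Section 5 constructs the blocks. Section 6 gives the rounding algorithm, and Section 7 derives the main theorems.

## 2 Preliminaries and Notation

Logarithms are base 2. We assume that $n\ge4$ and that every job has a finite processing time on some machine. A set of jobs is *down-closed* if it contains all predecessors of its members. A *chain* is a sequence $v_1\prec\dots\prec v_\ell$.

**Number of machines.** We may assume that $m\le n^2$. If a job runs outside its $n$ fastest machines, then one of those machines is unused, and moving the job there increases no completion time. So we keep only machines that are among the $n$ fastest for some job.

**Discretization.** Let $N=2^L$ be the smallest power of two with $N\ge2n$. Given a target $T$, the *rounded instance* has processing times $\lceil np_{iv}/T\rceil$.

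**Claim 2.1.** If a down-closed set can be scheduled by time $T$, then in the rounded instance it can be scheduled by time $N$, with integer start times. Conversely, a schedule of length $X$ for the rounded instance gives one of length $XT/n$ for the original instance.

*Proof.* Keep the assignment and the order on each machine, and start each job as early as possible. The makespan is then the length of a longest path in the graph of precedence and machine-order constraints. After scaling by $n/T$, this length is at most $n$. Rounding adds less than 1 per job. The converse follows by rescaling. ∎

In Sections 3–6, $p_{iv}$ refers to the rounded instance.

## 3 A Lifted Relaxation

**Relaxation.** A *placement* of job $v$ is a triple $(v,i,t)$ of one of two kinds.

- In a regular placement, $i$ is a machine and $t$ is an integer with $0\le t\le N-p_{iv}$. The placement occupies the slots $(i,t),\dots,(i,t+p_{iv}-1)$.
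- The *rejection* of $v$ is $(v,\bot,N)$. It occupies no slot, and we set $p_{\bot v}=0$.

The placement starts at $t$ and ends at $t+p_{iv}$. We introduce a variable $x_\sigma$ for each placement $\sigma$.

We look for a *pseudo-expectation* $\tilde{\mathbb E}$, a linear functional on polynomials of degree at most 2 in these variables, modulo $x_\sigma^2=x_\sigma$. In the constraints below, $\chi$ ranges over the constant 1 and all variables $x_\pi$.

1. $\tilde{\mathbb E}[1]=1$, and $\tilde{\mathbb E}[x_\sigma\chi]\ge0$ for all $\sigma$.
2. For every job $v$, $\ \sum_{\sigma\text{ a placement of }v}\tilde{\mathbb E}[x_\sigma\chi]=\tilde{\mathbb E}[\chi]$.
3. For every slot $(i,t)$, $\ \sum_{\sigma\text{ occupying }(i,t)}\tilde{\mathbb E}[x_\sigma\chi]\le\tilde{\mathbb E}[\chi]$.
4. $\tilde{\mathbb E}[x_\pi x_\sigma]=0$ whenever $\pi$ places $u$, $\sigma$ places $v$, $u\prec v$, and $\sigma$ starts before $\pi$ ends.

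These constraints form a linear program of polynomial size. Every schedule of a down-closed set that has integer start times and ends by time $N$ gives a feasible solution, in which the remaining jobs are rejected.

**Basic properties.** By constraints 1 and 2, $\tilde{\mathbb E}$ defines a genuine joint distribution on the placements of any two jobs, and these distributions have consistent marginals. We write $\tilde{\Pr}$ for their probabilities. Let $s_v$ and $p_v$ be the start time and length of the placement of $v$, and let $v\to i$ be the event that it uses machine $i$. Define

$$\bar s_v=\tilde{\mathbb E}[s_v],\qquad \bar p_v=\tilde{\mathbb E}[p_v],\qquad x_{iv}=\tilde{\Pr}(v\to i).$$

The set of *accepted* jobs is

$$J^\circ=\{v:\tilde{\Pr}(v\text{ is rejected})\le1/4\}.$$

**Claim 3.1.** If $u\prec v$, then $s_v\ge s_u+p_u$ with probability 1, and hence $\bar s_v\ge\bar s_u+\bar p_u$. The set $J^\circ$ is down-closed. Every $v\in J^\circ$ has $0\le\bar s_v<N$ and $\bar p_v>0$.

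*Proof.* The first statement is constraint 4. Regular placements start before $N$, so rejecting $u$ forces the rejection of $v$. This gives the second statement. The third holds because an accepted job has a regular placement with positive probability. ∎

Summing constraint 3 over $t$ with $\chi=1$ gives

$$\sum_v x_{iv}p_{iv}\le N\qquad\text{for every machine }i.\tag{1}$$

Here and below, terms with $x_{iv}=0$ are omitted. Conditioning gives a local version of this bound.

**Lemma 3.2.** Fix a job $z$, a machine $i$, a number $D\ge0$, and an integer $f\ge1$. Let $S$ be a set of jobs such that every $v\in S$ satisfies

$$z\preceq v,\qquad x_{iv}>0,\qquad p_{iv}\le f,\qquad \tilde{\mathbb E}[s_v-s_z\mid v\to i]\le D.$$

Then $\sum_{v\in S}x_{iv}p_{iv}\le4D+2f$.

*Proof.* For $v\in S$, let $\mathcal E_v$ be the event that $v\to i$ and $0\le s_v-s_z\le2D$. Since $s_v-s_z$ is nonnegative, Markov's inequality gives $\tilde{\Pr}(\mathcal E_v)\ge x_{iv}/2$.

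Fix a placement $\pi$ of $z$, with start time $t$. All placements $(v,i,t')$ with $v\in S$ and $t\le t'\le t+2D$ lie within a common range of at most $2D+f$ slots. Each of them occupies $p_{iv}$ slots. Summing constraint 3 over this range with $\chi=x_\pi$ gives

$$\sum_{v\in S}p_{iv}\,\tilde{\Pr}(\mathcal E_v\text{ and }z\text{ has placement }\pi)\le(2D+f)\,\tilde{\mathbb E}[x_\pi].$$

Summing over $\pi$ yields $\sum_{v\in S}p_{iv}\tilde{\Pr}(\mathcal E_v)\le2D+f$, and the lemma follows. ∎

## 4 A Moment Inequality for Hierarchical Delays

This section is independent of scheduling. Let $V$ be a finite set with partitions $\mathcal P_{-1},\mathcal P_0,\dots,\mathcal P_L$. Each partition refines the next, and $\mathcal P_{-1}$ consists of singletons. Write $B_k(v)$ for the block of $\mathcal P_k$ that contains $v$. The *children* of a level-$k$ block are the level-$(k-1)$ blocks inside it. We regard blocks at different levels as distinct, even if they are equal as sets.

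Every block $B$ at a level $k\ge0$ receives an independent delay $\xi_B$, uniform in $\{0,\dots,2^k-1\}$. Let

$$g(v)=\sum_{k=0}^L\xi_{B_k(v)}.$$

Fix an integer $f\ge1$, and put $\phi_k=\min(1,f2^{-k})$. Note that $\phi_{-1}=1$.

Each $v\in V$ has a size $a_v\in[0,1]$ and a half-open target interval $Q_v$ of length $f$. It is *active* with probability $y_v$, independently of everything else. We say that $v$ *hits* if it is active and $g(v)\in Q_v$. Let $Y$ be the total size of the elements that hit.

**Lemma 4.1.** Suppose that numbers $\Lambda\ge1$ and $\rho_k(v)\ge0$ satisfy the following conditions.

(a) For all $v$ and $0\le k\le L$,
$$\phi_{k-1}\sum_{u\in B_k(v):\ \rho_k(u)\le\rho_k(v)}a_uy_u\ \le\ \rho_k(v).$$

(b) For all $v$, $\ \sum_{k=0}^L\rho_k(v)\le\Lambda$.

(c) $\phi_L\sum_{u\in V}a_uy_u\le\Lambda$.

Then $\mathbb E\bigl[e^{Y/(6\Lambda)}\bigr]\le2$.

When all $\rho_k(v)$ equal 1, the lemma says that the $p$-th moment of $Y$ is $O(p(L+1))^p$. This is the order of the Bell-number bound in [MOT24]. Allowing $\rho_k$ to vary saves a logarithmic factor in our application.

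*Proof.* Let $\theta=1/(6\Lambda)$. Since $e^{\theta a_v}\le1+2\theta a_v$,

$$\mathbb E[e^{\theta Y}]\le\sum_{S\subseteq V}\Pr(\text{all }v\in S\text{ hit})\prod_{v\in S}2\theta a_v.\tag{2}$$

*The probability of one set.* Fix $S$. We give a *leader* to every block that meets $S$, working from the bottom up. A singleton is its own leader. At level $k\ge0$, the leader of a block is the leader of one of its children, chosen to maximize $\rho_k$. Ties are broken by a fixed order on $V$. For $v\in S$, let $\mathrm{top}(v)$ be the highest level at which $v$ leads its block. We claim that

$$\Pr(\text{all }v\in S\text{ hit})\le\prod_{v\in S}y_v\,\phi_{\mathrm{top}(v)}.\tag{3}$$

To each $v\in S$ with $\mathrm{top}(v)\ge0$, assign the delay of $B_{\mathrm{top}(v)}(v)$. These delays are distinct, because a block has only one leader. Fix all other delays, and reveal the assigned ones in order of decreasing $\mathrm{top}$.

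If $v\in S$ lies in the block assigned to some $u\ne v$, then $v$ does not lead that block, so $\mathrm{top}(v)<\mathrm{top}(u)$. Hence, when the delay assigned to $v$ is revealed, every other term of $g(v)$ is already known. At most $f$ of the $2^{\mathrm{top}(v)}$ values of this delay put $g(v)$ in $Q_v$. Activity is independent of the delays, so (3) follows.

*The sum over all sets.* Let $c_v=2\theta a_vy_v$, and define

$$W_k(v)=\sum_S\ \prod_{u\in S\setminus\{v\}}c_u\,\phi_{\mathrm{top}(u)},$$

where $S$ ranges over the subsets of $B_k(v)$ for which $v$ is the leader of $B_k(v)$. Then $W_{-1}(v)=1$.

For $k\ge0$, split such a set $S$ among the children of $B_k(v)$. The part in $B_{k-1}(v)$ is led by $v$. Every other part is either empty or led by some $u$ with $\rho_k(u)\le\rho_k(v)$ and $\mathrm{top}(u)=k-1$. Applying $1+x\le e^x$ to the factor of each other child, we get

$$W_k(v)\le W_{k-1}(v)\exp\Bigl(\phi_{k-1}\sum_{u\in B_k(v):\ \rho_k(u)\le\rho_k(v)}c_uW_{k-1}(u)\Bigr).$$

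We show by induction on $k$ that $W_k(v)\le2$ for all $v$. If this holds at all levels below $k$, then (a) and (b) give

$$W_k(v)\le\exp\Bigl(4\theta\sum_{j=0}^k\rho_j(v)\Bigr)\le e^{2/3}<2.$$

Finally, substitute (3) into (2) and split $S$ among the level-$L$ blocks. By (c),

$$\mathbb E[e^{\theta Y}]\le\prod_{B\in\mathcal P_L}\Bigl(1+\phi_L\sum_{v\in B}c_vW_L(v)\Bigr)\le e^{4\theta\Lambda}<2.\qquad∎$$

## 5 Decomposing the Precedence Order

Fix a feasible $\tilde{\mathbb E}$. In this section and the next, all jobs belong to $J^\circ$. For $0\le k\le L$, define

$$A_k(v)=\Bigl\{u\preceq v:\ \bar s_u\ge\bigl(\lfloor\bar s_v/2^k\rfloor-2\bigr)2^k\Bigr\}.$$

This set contains $v$. Given a permutation of the jobs, the level-$k$ *anchor* $z_k(v)$ is the first element of $A_k(v)$ in the permutation. By definition,

$$z_k(v)\preceq v\qquad\text{and}\qquad\bar s_v-\bar s_{z_k(v)}\le3\cdot2^k.\tag{4}$$

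Let $q=\lceil\log(4(L+1)n^2)\rceil$. We call the permutation *good* if the following holds for all $k,u,v$. Whenever $A_k(u)\subseteq A_k(v)$ and $|A_k(u)|\ge|A_k(v)|/2$, the anchor $z_k(u)$ is among the first $q$ elements of $A_k(v)$.

In a uniformly random permutation, the first $q$ elements of $A_k(v)$ all miss such a set $A_k(u)$ with probability at most $2^{-q}$. By the union bound, the permutation is good with probability at least $3/4$. Goodness can be checked in polynomial time.

We now show that anchors change rarely along chains. Define

$$\Delta(u,v)=\sum_{k:\ z_k(u)\ne z_k(v)}2^{k+1}.$$

**Lemma 5.1.** If the permutation is good, then every chain $v_1\prec\dots\prec v_\ell$ satisfies

$$\sum_{a=1}^{\ell-1}\Delta(v_a,v_{a+1})\le2qN(L+1+8\log n)=O(N\log^2n).$$

*Proof.* Let $X_k$ be the number of indices $a$ with $z_k(v_a)\ne z_k(v_{a+1})$. The left-hand side equals $2\sum_k2^kX_k$. By Claim 3.1, $\bar s$ is strictly increasing along the chain and lies in $[0,N)$.

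*One window.* Fix $k$ and write $r=2^k$. The jobs of the chain with $\bar s_v\in[jr,(j+1)r)$ form a consecutive subchain, which we call window $j$. At most $N/r$ windows are nonempty. Within a window, the sets $A_k(v)$ increase under inclusion. Let $A_j^-$ and $A_j^+$ be the first and the last of them.

Split a nonempty window into segments according to the value of $\lfloor\log(|A_k(v)|/|A_j^-|)\rfloor$. Let $w$ be the last job of a segment. By goodness, every anchor in this segment is among the first $q$ elements of $A_k(w)$. As the sets grow, the anchor can only move earlier in the permutation. So a segment accounts for at most $q$ changes, including the step that enters it. Therefore,

$$X_k\le q\Bigl(\frac Nr+\sum_{j\text{ nonempty}}\log\frac{|A_j^+|}{|A_j^-|}\Bigr).\tag{5}$$

*Telescoping over levels.* For real $t$ and $y$, let

$$U(t,y)=\{u:\ \bar s_u\ge y,\text{ and }u\preceq v_a\text{ for some }a\text{ with }\bar s_{v_a}\le t\},$$

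and let $F(t,y)=\log\max(1,|U(t,y)|)$. The function $F$ is nondecreasing in $t$ and nonincreasing in $y$. It is at most $\log n$, and it vanishes if $t<0$ or $y\ge N$. Hence

$$G_k=\int_{-\infty}^{\infty}F(t,t-2^k)\,dt\qquad\text{satisfies}\qquad0\le G_k\le(N+2^k)\log n.$$

For a nonempty window $j$, we have $A_j^+\subseteq U((j+1)r,(j-2)r)$ and $A_j^-\supseteq U(jr,(j-2)r)$. So

$$\log\frac{|A_j^+|}{|A_j^-|}\le F\bigl((j+1)r,(j-2)r\bigr)-F\bigl(jr,(j-2)r\bigr).$$

The right-hand side is nonnegative for every integer $j$. By monotonicity of $F$,

$$r\,F\bigl((j+1)r,(j-2)r\bigr)\le\int_{(j+1)r}^{(j+2)r}F(t,t-4r)\,dt,$$

$$r\,F\bigl(jr,(j-2)r\bigr)\ge\int_{(j-1)r}^{jr}F(t,t-r)\,dt.$$

Summing over all integers $j$ and using (5), we obtain $2^kX_k\le q(N+G_{k+2}-G_k)$. The sum over $k$ telescopes:

$$\sum_{k=0}^L2^kX_k\le q\bigl((L+1)N+G_{L+1}+G_{L+2}\bigr)\le qN(L+1+8\log n).\qquad∎$$

## 6 Rounding the Relaxation

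### 6.1 Algorithm

Fix a good permutation. For $0\le k\le L$, two jobs belong to the same level-$k$ block if their anchors agree at all the levels $k,k+1,\dots,L$. Level $-1$ consists of singletons. These partitions are nested, as required in Section 4.

**Admissible machines.** When $x_{iv}>0$, define

$$R_k(i,v)=2^{-k}\,\tilde{\mathbb E}[s_v-s_{z_k(v)}\mid v\to i].$$

This quantity is nonnegative. Machine $i$ is *admissible* for $v$ if

$$x_{iv}>0,\qquad p_{iv}\le4\bar p_v,\qquad\sum_{k=0}^LR_k(i,v)\le12(L+1).$$

**Claim 6.1.** For every $v\in J^\circ$, the sum of $x_{iv}$ over the admissible machines is at least $1/4$.

*Proof.* Rejection has probability at most $1/4$. By Markov's inequality, the machines that violate the second condition have total probability at most $1/4$. By (4), $\sum_ix_{iv}R_k(i,v)\le3$ for each $k$. So the machines that violate the third condition also have total probability at most $1/4$. ∎

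Let $y_{iv}$ be the distribution obtained by normalizing $x_{iv}$ over the admissible machines, with $y_{iv}=0$ for the others. Then $y_{iv}\le4x_{iv}$.

**Frames and base times.** Let $b=\lceil\log n\rceil$. A *frame* is an interval $[af,(a+1)f)$, where $f\in\{1,b,b^2,\dots\}$ and $a\ge0$ is an integer. Let $f_{iv}$ be the smallest power of $b$ that is at least $p_{iv}$, so that $f_{iv}<b\,p_{iv}$.

The *base time* of $v$ is

$$\beta(v)=\max_{v_1\prec\dots\prec v_\ell=v}\ \sum_{a=1}^{\ell-1}\bigl(\Delta(v_a,v_{a+1})+8b\,\bar p_{v_a}\bigr).$$

It can be found by a longest-path computation. By Claim 3.1, the values $\bar p_{v_a}$ along a chain sum to at most $N$. Together with Lemma 5.1, this gives $\beta(v)=O(N\log^2n)$. Set

$$H=\bigl\lceil\max_v\beta(v)\bigr\rceil+2N+2bN,\qquad\Lambda=392(L+1),\qquad\kappa=6\Lambda\ln(16mH).$$

Then $H=O(N\log^2n)$ and $\kappa=O(\log^2n)$.

**Algorithm 1** (rounding).

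1. Sample permutations until one is good. Compute the blocks, the distributions $y_{iv}$, and the base times.
2. Independently for each job $v$, choose a machine $i(v)$ according to $y_{iv}$.
3. Sample the block delays as in Section 4, and let $\tau(v)=\beta(v)+g(v)$.
4. Assign $v$ to the frame $I_v$ that is the first frame of length $f_{i(v)v}$ starting at or after $\tau(v)$.
5. If some machine has more than $\kappa|I|$ work assigned to some frame $I$, return to step 2.
6. Process the used frames one after another, in order of their left endpoints. Give frame $I$ a stage of length $\kappa|I|$. During this stage, each machine runs its jobs with $I_v=I$ in any order.

### 6.2 Analysis

We first check the precedence constraints.

**Claim 6.2.** Every frame $I_v$ lies in $[0,H)$. If $u\prec v$, then $I_u$ ends no later than $I_v$ begins.

*Proof.* We have $I_v\subseteq[\tau(v),\tau(v)+2f_{i(v)v})$. Since $0\le g(v)<2N$ and $f_{i(v)v}\le bN$, the first statement follows.

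Let $u\prec v$. If all their anchors agree, then $g(u)=g(v)$. Otherwise, let $k$ be the highest level at which the anchors differ. The two jobs share their blocks above level $k$, so $|g(u)-g(v)|<2^{k+1}\le\Delta(u,v)$. By the definition of $\beta$, in both cases

$$\tau(v)\ge\tau(u)+8b\,\bar p_u.$$

The machine $i(u)$ is admissible, so $2f_{i(u)u}\le2b\,p_{i(u)u}\le8b\,\bar p_u$. Hence $I_u$ ends by $\tau(v)$. ∎

Next we bound the loads.

**Lemma 6.3.** Each execution of steps 2–4 passes the test in step 5 with probability at least $3/4$.

*Proof.* Fix a machine $i$ and a frame $I=[af,(a+1)f)$. We apply Lemma 4.1 to the set $V$ of jobs $v$ such that $i$ is admissible for $v$ and $f_{iv}=f$. The partitions are our blocks, restricted to $V$. A job is active if it chooses machine $i$. We set

$$y_v=y_{iv},\qquad a_v=p_{iv}/f,\qquad Q_v=\bigl((a-1)f-\beta(v),\ af-\beta(v)\bigr].$$

Then $fY$ is exactly the work of machine $i$ in frame $I$. Take

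$$\rho_k(v)=32R_k(i,v)+8.$$

To check condition (a), fix $v$ and $k$. Every $u\in B_k(v)$ has the same level-$k$ anchor $z=z_k(v)$. If also $\rho_k(u)\le\rho_k(v)$, then

$$\tilde{\mathbb E}[s_u-s_z\mid u\to i]\le2^kR_k(i,v).$$

So Lemma 3.2 applies to these jobs with $D=2^kR_k(i,v)$. Using $y_{iu}\le4x_{iu}$, we bound the left-hand side of (a) by

$$\phi_{k-1}\cdot\frac4f\bigl(4\cdot2^kR_k(i,v)+2f\bigr)\le32R_k(i,v)+8.$$

Here we used $\phi_{k-1}\le f2^{1-k}$ for the first term and $\phi_{k-1}\le1$ for the second.

Condition (b) follows from admissibility, since $\sum_k\rho_k(v)\le(32\cdot12+8)(L+1)=\Lambda$. Condition (c) follows from (1), since its left-hand side is at most $(f/N)(4N/f)=4$.

By Lemma 4.1 and Markov's inequality,

$$\Pr(Y>\kappa)\le2e^{-\kappa/(6\Lambda)}=\frac1{8mH}.$$

There are $m$ machines and at most $2H$ frames inside $[0,H)$. A union bound completes the proof. ∎

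**Theorem 6.4.** Given a feasible $\tilde{\mathbb E}$, Algorithm 1 runs in expected polynomial time and returns a feasible schedule of $J^\circ$. The schedule has length $O(KN\log^4n)$, where $K$ is the number of distinct frame lengths used. Always $K=O(\log n/\log\log n)$, and $K\le1$ if all finite processing times are equal.

*Proof.* The expected number of repetitions in steps 1 and 5 is constant, by Section 5 and Lemma 6.3. The test in step 5 ensures that the work of each machine fits in each stage. By Claim 6.2, if $u\prec v$, then the stage of $u$ comes strictly before the stage of $v$. So the schedule is feasible.

Frames of one length are disjoint and lie in $[0,H)$, so their stages have total length at most $\kappa H$. The whole schedule therefore has length at most $K\kappa H=O(KN\log^4n)$. Finally, frame lengths are powers of $b$ that are at most $bN$, so $K\le2+\log_bN$. ∎

## 7 Algorithms for Makespan and Weighted Completion Time

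We return to the original processing times. Let $\alpha=O(\log^5n/\log\log n)$ in general, and let $\alpha=O(\log^4n)$ when all finite processing times are equal.

**Lemma 7.1.** Given $T$ and weights $w_v\ge0$, we can find, in expected polynomial time, a down-closed set $J_T$ and a schedule for it of length at most $\alpha T$. Moreover, the completion times $C^*_v$ of every schedule of $J$ satisfy

$$w(J\setminus J_T)\le4\,w(\{v:C_v^*>T\}).$$

*Proof.* Form the rounded instance for $T$, and minimize $\sum_vw_v\tilde{\Pr}(v\text{ is rejected})$ over the relaxation. The set $\{v:C^*_v\le T\}$ is down-closed. By Claim 2.1, the minimum is at most $w(\{v:C_v^*>T\})$.

Let $J_T=J^\circ$. Each job outside $J_T$ is rejected with probability more than $1/4$, which gives the weight bound. Theorem 6.4 and Claim 2.1 give a schedule of length $O(KN\log^4n)\cdot T/n\le\alpha T$, since $N<4n$. ∎

*Proof of Theorem 1.1.* Apply Lemma 7.1 with unit weights for $T=1,2,4,\dots$, and stop as soon as $J_T=J$. This happens at the latest when $T$ first reaches the optimal makespan $\mathrm{OPT}$. The number of iterations is polynomial in the input size, and the resulting schedule has length at most $2\alpha\cdot\mathrm{OPT}$. ∎

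*Proof of Theorem 1.3.* Let $j^*$ be the smallest integer with $2^{j^*}\ge\sum_v\min_ip_{iv}$. For $0\le j<j^*$, let $S_j=J_{2^j}$ be the set given by Lemma 7.1. Let $S_{j^*}=J$, scheduled one job at a time in a topological order, with each job on its fastest machine.

Concatenate these schedules, keeping only the first occurrence of each job. All the sets $S_j$ are down-closed, so the result is feasible.

Let $j(v)$ be the first index with $v\in S_{j(v)}$. Then

$$C_v\le2\alpha\,2^{j(v)}=2\alpha\Bigl(1+\sum_{j<j(v)}2^j\Bigr).$$

Let $C^*_v\ge1$ be the completion times in an optimal schedule. By Lemma 7.1,

$$\begin{aligned}\sum_vw_vC_v&\le2\alpha\Bigl(w(J)+\sum_{j<j^*}2^j\,w(J\setminus S_j)\Bigr)\\&\le2\alpha\Bigl(w(J)+4\sum_vw_v\sum_{j\ge0:\ 2^j<C^*_v}2^j\Bigr)\le18\alpha\sum_vw_vC^*_v.\qquad∎\end{aligned}$$
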